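\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\bS{\mathbf{S}}
\def\geo{\mathrm{geo}}
\def\ab{\mathrm{ab}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}

\newenvironment{proof}{\smallskip\noindent{\bf Proof.~}}{\hfill$\Box$\bigskip}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{{\bf Frobenius tori of arbitrary exponential sums: simultaneous independence and isogenies}\thanks{Keywords: exponential sums, linear independence of zeros, Frobenius tori, Artin--Schreier curves. AMS classification: 11T23, 11G20, 14F20.}}
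\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f$ be a regular function on an affine variety $X$ over $\F_p$. The reciprocal zeros and poles of the $L$-function of the exponential sums of $f$ are Weil numbers. The {\em linear independence problem} asks for the multiplicative relations among these numbers, or among those of several such $L$-functions. It is the function field counterpart of the Grand Simplicity Hypothesis of M. Rubinstein and P. Sarnak [RS] (see [Cha]). Some relations are imposed by geometry, because Frobenius lies in a monodromy group, and one expects that as a rule there are no others.

This is known for {\em most} members of a family. The qualitative form goes back to J.-P. Serre's theory of Frobenius tori ([Se], and [Chi] for lisse sheaves). Building on work of N. Chavdarov [Chav], E. Kowalski [Ko] obtained a quantitative form for families of curves by the large sieve; see also [AhSh] and [CFJ]. The work closest to ours is that of C. Perret-Gentil [PG], who treats hyper-Kloosterman sums, Birch sums and certain Dirichlet characters. These results leave out an exceptional set of parameters and concern a fixed number of $L$-functions. The sieve also requires the monodromy modulo auxiliary primes to be known, and for exponential sums it is applied in large extensions of the prime field.

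We show here that over a prime field of large characteristic there is no exceptional set. No assumption is made on $X$, on $f$ or on the monodromy, and all the sums can be considered at once. Precisely, fix a bound $D$ for the number of variables, the number of equations and the degrees, and take any finite collection of pairs $(X,f)$ within this bound. It may consist of all of them. The sums of the functions $af$, $a\neq 0$, are governed by a lisse sheaf on $\Gm$. Let $H$ be the identity component of its geometric monodromy group, and let $s$ be the semisimple part of Frobenius at $a=1$, normalized to have eigenvalues of modulus one. Our main result (Theorem \ref{main}) is that, for $p>p_0(D)$,
$$Z_H(s)^{\circ}\subset\overline{\langle s\rangle}.$$
On the left is the connected centralizer of $s$ in $H$, on the right the Zariski closure of the group generated by $s$. Thus this centralizer is a torus, and every multiplicative relation among the eigenvalues of Frobenius holds identically on it. If $s$ acts on $H$ by an inner automorphism, the Frobenius torus contains a maximal torus of $H$. One may twist by multiplicative characters of bounded order, and by arbitrary ones if the number of sums is bounded.

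Section 2 treats a bounded number of sums. The starting point is that the sums of $f$ and of $af$ are Galois conjugate, so a relation at $a=1$ gives one at every $a\in\F_p^*$. Averaging over Galois conjugates is a method of D. Rohrlich [Ro], and conjugation was combined with monodromy by B. Fisher [Fi] to separate Kloosterman sums. Deligne's equidistribution theorem can only detect relations whose exponents are less than a small power of $p$. However, the eigenvalues have bounded degree over $\Q^{\ab}$. The height bound of F. Amoroso and U. Zannier [AZ], which extends [AD], then shows that all relations follow from relations with exponents $(\log p)^{O(1)}$.

Equidistribution cannot treat all the sums together: there are only $p-1$ Frobenius elements, and the rank of $H$ may be much larger than $p$. Section 3 uses instead the total ramification of $p$ in $\Q(\zeta_p)$. It implies that all relations follow from those involving boundedly many sums.

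Section 4 contains the main theorem and two applications. First, when $H$ is a special linear group in its standard representation, the characteristic polynomial of Frobenius is irreducible over $\Q^{\ab}$. Second, we decide when two Artin--Schreier curves $y^p-y=f(x)$, given by polynomials of bounded degree with doubly transitive monodromy, have isogenous Jacobians over $\overline{\F}_p$. Outside six degrees, this happens only when the curves are isomorphic. The section ends with an example in which $H$ is a large power of $G_2$. Section 5 indicates what the method leaves open.\\

{\bf Notation:} $p$ is an odd prime, $\zeta_p=e^{2\pi i/p}$ and $\psi(x)=\zeta_p^x$. Sheaves have coefficients in $\overline{\Q}_\ell$, $\ell\neq p$, which we identify with $\C$. The Artin--Schreier and Kummer sheaves are $\cL_{\psi(f)}$ and $\cL_{\chi(g)}$, and $t$ is the coordinate on $\Gm$. For $m\in\Z^n$ we write $x^m=\prod x_i^{m_i}$ and $\|m\|=\max|m_i|$; a permutation $\pi$ acts on $m$ by permuting the entries. The absolute logarithmic Weil height is denoted by $h$.

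\section{Frobenius tori: the case of bounded rank}

Let $k\subset\C$ be a field generated by roots of unity of order prime to $p$, and let $K=k(\zeta_p)$. The extension $K/k$ is totally ramified at every place above $p$. Its automorphisms are the $\sigma_c$, $c\in\F_p^*$, with $\sigma_c(\zeta_p)=\zeta_p^c$.

A {\em cyclotomic family of size $N$ over $k$} is a semisimple lisse sheaf $\cF$ on $\Gm$ over $\F_p$ with the following properties:\\

{\bf a.} its rank $n$, and its breaks at $0$ and $\infty$, are at most $N$;\\

{\bf b.} each irreducible summand is pure of an integer weight between $0$ and $N$, and its Frobenius eigenvalues are algebraic integers;\\

{\bf c.} the polynomials $P_a(T)=\det(T-\mathrm{Fr}_a\mid\cF)$, $a\in\F_p^*$, lie in $K[T]$ and satisfy $\sigma_cP_a=P_{ca}$.\\

\noindent Purity refers to all complex conjugates of the eigenvalues. These conditions are preserved if $k$ is enlarged.

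We twist each summand of weight $w$ by the constant sheaf with eigenvalue $p^{-w/2}$. Let $G\supset G_{\geo}$ be the arithmetic and geometric monodromy groups of the resulting sheaf, in $GL_n(\C)$. They are reductive, and $H:=G_{\geo}^{\circ}$ is semisimple [De, 1.3.9]. Put $\delta=\dim G/G_{\geo}$. Fix a maximal compact subgroup $\bG$ of $G$. It meets every component of $G$, and $\bH=\bG\cap H$ is a maximal compact subgroup of $H$.

For $a\in\F_p^*$ the semisimple part of Frobenius at $a$ is conjugate in $G$ to an element $s_a\in\bG$. Let $\Theta_a$ be the Zariski closure of $\langle s_a\rangle$. Let $\bS_a$ be a maximal torus of $Z_{\bH}(s_a)$; its Zariski closure $S_a$ is a maximal torus of $Z_H(s_a)$. In a basis which diagonalizes both $s_a$ and $S_a$, we denote by $\lambda_1(a),\dots,\lambda_n(a)$ the eigenvalues of $s_a$ and by $\eps_1(a),\dots,\eps_n(a)$ the corresponding characters of $S_a$. The group of relations is
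$$\Lambda_a=\{m\in\Z^n:\ \lambda(a)^m\mbox{ is a root of unity}\}.$$
Since $\Theta_a$ is cut out in the diagonal torus by the characters which are trivial on $s_a$, we have $\dim\Theta_a=n-\mathrm{rank}\,\Lambda_a$. We call $a$ {\em generic} if $\eps(a)^m=1$ for all $m\in\Lambda_a$. As $S_a$ is connected, this means that $S_a\subset\Theta_a$.

The aim of this section is to show that every $a$ is generic when $p$ is large in terms of $N$.

\subsection{Preliminaries}

\subsubsection{Small relations}

The main theorem of [AZ] gives an absolute constant $c>0$ such that
$$h(\beta)\geq\frac{c}{d}\Big(\frac{\log\log 5d}{\log 2d}\Big)^{13},\qquad d=[\Q^{\ab}(\beta):\Q^{\ab}],$$
for every non-zero algebraic number $\beta$ which is not a root of unity. We combine it with the following standard lemma (compare [LP]).

\begin{lemma}\label{small}
Let $\beta_1,\dots,\beta_n$ be non-zero algebraic numbers of height at most $A$. Assume that each element of the group they generate is a root of unity or has height at least $\eta>0$. Then the group of $m\in\Z^n$ such that $\beta^m$ is a root of unity has a subgroup of finite index generated by at most $n$ vectors of norm at most $(nA/\eta+1)^n$.
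\end{lemma}
\begin{proof}
The $\beta_i$ span a subspace of $\overline{\Q}^*\otimes\Q$, of dimension $r$ say, on which $h$ defines a norm. The case $r=0$ is clear. Otherwise renumber so that $\beta_1,\dots,\beta_r$ has the largest determinant, in absolute value, among all choices of $r$ of the $\beta_i$. For $j>r$, Cramer's rule gives $\beta_j=\prod_{i\leq r}\beta_i^{x_i}$ in this space, with $x_i\in\Q$ and $|x_i|\leq1$.

Put $Q=\lfloor nA/\eta\rfloor+1$. By Dirichlet's theorem there are integers $q,y_1,\dots,y_r$ with $1\leq q\leq Q^r$ and $|qx_i-y_i|<1/Q$. In particular $|y_i|\leq q$. The number $\beta_j^q\prod\beta_i^{-y_i}$ has height at most $rA/Q<\eta$, so it is a root of unity. The $n-r$ relations obtained in this way are linearly independent.
\end{proof}

\subsubsection{An integration lemma}

We need a weak form of Weyl's integration formula for disconnected groups. Haar measures have total mass $1$.

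\begin{lemma}\label{weyl}
Let $s\in\bG$ and let $\bS$ be a maximal torus of $Z_{\bH}(s)$.\\
1. Every element of $s\bH$ is $\bH$-conjugate to an element of $s\bS$.\\
2. If $\Psi\geq0$ is continuous on $s\bH$ and invariant under $\bH$-conjugation, then
$$\int_{\bH}\Psi(sx)\,dx\leq 2^{\dim\bH}\int_{\bS}\Psi(sy)\,dy.$$
3. If $s,s'\in\bG$ have conjugate images in the image of $G\to\Out(H)$, then the corresponding tori $\bS,\bS'$ have the same dimension.
\end{lemma}
\begin{proof}
1. Give $\bG$ a bi-invariant metric. Then $\bH$ acts on $s\bH$ by isometries. After left translation, the tangent space at $s$ to the orbit of $s$ is $(\Ad s^{-1}-1)\mathrm{Lie}\,\bH$, whose orthogonal complement is $\mathrm{Lie}\,Z_{\bH}(s)$. A shortest geodesic from a point of $s\bH$ to this orbit meets it orthogonally. So the point is conjugate to $s\exp Y$ with $Y\in\mathrm{Lie}\,Z_{\bH}(s)$. Finally $Y$ is conjugate under $Z_{\bH}(s)$ to an element of $\mathrm{Lie}\,\bS$.\\
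2. By 1., the map $\bH/\bS\times\bS\to s\bH$, $(x,y)\mapsto xsyx^{-1}$, is onto. Source and target have the same dimension and the same volume. The Jacobian is the absolute value of the determinant of $\Ad(sy)^{-1}-1$ on $(\mathrm{Lie}\,\bS)^{\perp}$, which is at most $2^{\dim\bH}$. The area formula gives the inequality.\\
3. After conjugating $s'$ in $\bG$, we may assume that it acts on $\bH$ like an element of $s\bH$. By 1. it then centralizes a conjugate of $\bS$, so $\dim\bS'\geq\dim\bS$. We conclude by symmetry.
\end{proof}

\subsection{Accidental relations are rare}

The number of components of $G$ need not be bounded in terms of $N$. For this reason we compare each $s_a$ with the average over its own coset $s_a\bH$.

\begin{proposition}\label{count}
Let $\cF$ be a cyclotomic family of size $N$, let $m\in\Z^n$, and let $R\geq1$ be an integer. Put $u(a)=\omega\kappa(a)\psi(ba)$, where $|\omega|=1$, $\kappa$ is a character of $\F_p^*$ and $b\in\F_p$. Let $E$ be the set of $a\in\F_p^*$ for which there is a permutation $\pi$ with
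$$\lambda(a)^{\pi m}=u(a)\quad\mbox{and}\quad\eps(a)^{\pi m}\neq1.$$
Then
$$|E|\leq 2^{N^2}N!\,\frac pR+2N\cdot N!\,(2R\|m\|+N)^{N^2}\sqrt p.$$
\end{proposition}
\begin{proof}
On the unit circle put
$$\varphi(z)=\Big|\frac1R\sum_{j=0}^{R-1}z^j\Big|^2=\sum_{|j|<R}c_jz^j.$$
Then $\varphi\geq0$, $c_j\geq0$, $c_0=1/R$ and $\varphi(1)=\sum c_j=1$. For $g\in\bG$ with eigenvalues $z=(z_1,\dots,z_n)$, define
$$\Phi_a(g)=\sum_{\pi}\varphi\big(u(a)^{-1}z^{\pi m}\big),$$
the sum being over all $n!$ permutations. This is a continuous class function. Let $\Phi_a^0$ be the part of the sum $\Phi_a(s_a)$ which comes from the $\pi$ with $\eps(a)^{\pi m}=1$. Then $\Phi_a(s_a)-\Phi_a^0$ is non-negative, and it is at least $1$ if $a\in E$.

For $y\in\bS_a$, the difference $\Phi_a(s_ay)-\Phi_a^0$ is the sum of the terms with $\eps(a)^{\pi m}\neq1$. Each is non-negative and has mean $1/R$ on $\bS_a$. By Lemma \ref{weyl}, $\Phi_a-\Phi_a^0$ is non-negative on $s_a\bH$ and has mean at most $2^{N^2}N!/R$ there. Hence
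\begin{equation}\label{discr}
|E|\leq 2^{N^2}N!\,\frac pR+\sum_{a\in\F_p^*}\Big(\Phi_a(s_a)-\int_{\bH}\Phi_a(s_ax)\,dx\Big).
\end{equation}

Now $\Phi_a(g)=\sum_jc_ju(a)^{-j}\sum_\pi z^{j\pi m}$. Write $\Delta_\nu=\det(z_i^{\nu_l})$ and $\rho=(n-1,\dots,1,0)$. The identity $\Delta_\rho\sum_\pi z^{j\pi m}=\sum_\pi\Delta_{j\pi m+\rho}$ shows that $\sum_\pi z^{j\pi m}$ is a signed sum of at most $n!$ irreducible characters of $GL_n$. By Weyl's dimension formula, their dimensions are at most $(2R\|m\|+N)^{N^2}$.

Let $V$ be one of these representations. Since $H$ is normal in $G$, we have $V=V^H\oplus V'$ as $G$-modules, and
$$\tr(s_a\mid V)-\int_{\bH}\tr(s_ax\mid V)\,dx=\tr(s_a\mid V').$$
Regard $V'$ as a lisse sheaf of weight $0$, and tensor it with $\cL_{\kappa^{-j}(t)}\otimes\cL_{\psi(-jbt)}$. The result has no geometric coinvariants, because the twist has finite order and $V'$ contains no trivial $H$-module. Its breaks are at most $N$. So its only non-zero compactly supported cohomology group is $H^1_c$, of dimension at most $2N\dim V$ by the Euler--Poincar\'e formula. The trace formula and [De, 3.3.1] give
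$$\Big|\sum_{a\in\F_p^*}u(a)^{-j}\tr(s_a\mid V')\Big|\leq 2N\dim V\,\sqrt p.$$
Inserting this in (\ref{discr}) proves the proposition.
\end{proof}

\subsection{Every point is generic}

\begin{lemma}\label{gen}
We have $\dim\Theta_a\leq\dim S_a+\delta$, with equality if and only if $a$ is generic. In that case $Z_H(s_a)^{\circ}=S_a$.
\end{lemma}
\begin{proof}
The group $G/G_{\geo}$ is reductive, and the image of Frobenius at $a$ generates a Zariski dense subgroup of it. So it is diagonalizable, and $\Theta_a$ maps onto it. Thus $(\Theta_a\cap H)^{\circ}$ has dimension $\dim\Theta_a-\delta$. It is a central torus of $Z_H(s_a)^{\circ}$, hence it lies in $S_a$, and it equals $S_a$ exactly when $a$ is generic. In that case the connected reductive group $Z_H(s_a)^{\circ}$ has a central maximal torus, so it is a torus.
\end{proof}

\begin{theorem}\label{bounded}
For each $N$ there is $p_1(N)$ such that, for $p>p_1(N)$ and every cyclotomic family of size $N$ over any $k$, every $a\in\F_p^*$ is generic.
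\end{theorem}
\begin{proof}
Pulling back by $t\mapsto at$, we see that it is enough to treat the point $1$. We may assume that $k$ contains all roots of unity of order prime to $p$, and that $p>N!$. Let $L$ be the splitting field of $P_1$ over $K$. Since $[L:K]\leq N!$ and $\Q^{\ab}/K$ is a pro-$p$ extension, we have
\begin{equation}\label{LK}
L\cap\Q^{\ab}=K.
\end{equation}

Let $\alpha_i$ be the roots of $P_1$ and $w_i$ their weights. The numbers $\beta_i=\lambda_i(1)^2=\alpha_i^2/p^{w_i}$ lie in $L$. All their conjugates have modulus one and $p^N\beta_i$ is integral, so $h(\beta_i)\leq N\log p$. By [AZ], Lemma \ref{small} applies with an $\eta$ depending only on $N$. Doubling the vectors it provides, we obtain $m_1,\dots,m_r\in2\Z^n$, with $r\leq N$, which generate a subgroup of finite index of $\Lambda_1$ and satisfy
$$\|m_j\|\leq2(N^2\eta^{-1}\log p+1)^N.$$
By (\ref{LK}) we can write $\lambda(1)^{m_j}=\omega_j\psi(b_j)$, with $\omega_j$ a root of unity in $k$ and $b_j\in\F_p$.

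Let $a\in\F_p^*$ and extend $\sigma_a$ to $\overline{\Q}$. It maps the roots of $P_1$ to those of $P_a$ and preserves weights, so it maps the $\lambda_i(1)^2$ to the $\lambda_i(a)^2$ in some order. Hence there is a permutation $\pi_a$ with
$$\Lambda_a=\pi_a\Lambda_1,\qquad\lambda(a)^{\pi_am_j}=\omega_j\psi(b_ja).$$
In particular $\dim\Theta_a=\dim\Theta_1$. If $a$ is not generic, then $\eps(a)^{\pi_am_j}\neq1$ for some $j$, since the character group of $S_a$ is torsion free. Apply Proposition \ref{count} to each $m_j$, with $R=\lceil\log p\rceil$. We find that there are only $O_N(p/\log p)$ non-generic points.

Let $e$ be the order of the image of $G$ in $\Out(H)$. It is bounded in terms of $N$, as $H$ is semisimple of rank less than $N$, and we may assume $p>e$. The prime-to-$p$ geometric fundamental group of $\Gm$ is procyclic. So the homomorphism $\pi_1(\Gm)\to\Out(H)$ becomes geometrically trivial after pull-back by $t\mapsto t^e$. Hence $s_a$ and $s_1$ have conjugate images whenever $a$ is an $e$-th power in $\F_p^*$. There are at least $(p-1)/e$ such $a$, so for $p$ large one of them is generic. For this $a$, Lemmas \ref{gen} and \ref{weyl} give
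$$\dim\Theta_1=\dim\Theta_a=\dim S_a+\delta=\dim S_1+\delta.$$
By Lemma \ref{gen} again, the point $1$ is generic.
\end{proof}

\noindent Proposition \ref{count} also has the following consequence.

\begin{proposition}\label{irr}
Let $\cF$ be a cyclotomic family of size $N$ and rank $n\geq2$ with $H=SL_n$. If $p$ is large in terms of $N$, then every $P_a$ is irreducible over $\Q^{\ab}$.
\end{proposition}
\begin{proof}
Take $k$ and $L$ as in the preceding proof. By {\bf c.} it is enough to treat $P_1$. The sheaf $\cF$ is irreducible, hence pure of some weight $w$. Suppose that $P_1$ has a monic factor $Q\in\Q^{\ab}[T]$ of degree $r$, with $0<r<n$. By (\ref{LK}), $Q\in K[T]$.

The number $\beta=Q(0)^2/p^{rw}\in K$ has absolute value one at every place not above $p$, and $\sigma_a$ fixes every place above $p$. By Kronecker's theorem, $\sigma_a(\beta)/\beta$ is a root of unity. Write it as $\kappa(a)\psi(y(a))$, with $\kappa(a)$ of order prime to $p$. The cocycle relation shows that $\kappa$ is a character and that $y(aa')=ay(a')+y(a)$. Exchanging $a$ and $a'$, we get $y(a)=b(a-1)$ for some $b\in\F_p$. So $u(a):=\sigma_a(\beta)$ has the form required in Proposition \ref{count}.

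Let $m=(2,\dots,2,0,\dots,0)$, with $r$ entries equal to $2$. Since $\sigma_aQ$ divides $P_a$, we have $u(a)=\lambda(a)^{\pi m}$ for some $\pi$. Moreover $S_a$ is the diagonal torus of $SL_n$, so $\eps(a)^{\pi m}\neq1$. Thus $|E|=p-1$. For $p$ large this contradicts Proposition \ref{count} with $R=\lceil\log p\rceil$.
\end{proof}

\section{Frobenius tori: the case of unbounded rank}

In this section we assume that $[k:\Q]\leq N$. We consider a direct sum
$$\cF=\bigoplus_{i\in I}\cF_i$$
of cyclotomic families of size $N$ over $k$, where $I$ is a finite set of {\em arbitrary} cardinality. The notation of Section 2 refers to $\cF$, at a point $a$ which we fix and omit. We choose the diagonalizing basis compatibly with the direct sum. It is then indexed by a disjoint union $\Omega=\bigsqcup_{i\in I}\Omega_i$, with $|\Omega_i|\leq N$. For $J\subset I$, let $\Lambda_J\subset\Lambda$ be the group of relations supported on $\bigcup_{i\in J}\Omega_i$.

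\subsection{Short relations}

\begin{proposition}\label{short}
The groups $\Lambda_J$ with $|J|\leq N^2+1$ generate a subgroup of finite index of $\Lambda$.
\end{proposition}
\begin{proof}
Put $\beta_j=\lambda_j^2$ for $j\in\Omega$. Let $L$ be a finite Galois extension of $K$ containing all these numbers, and let $\Gamma=\mathrm{Gal}(L/K)$. For each $i$, the multiset $(\beta_j)_{j\in\Omega_i}$ is stable under $\Gamma$. So we may let $\Gamma$ act on $\Omega_i$ in such a way that $j\mapsto\beta_j$ is equivariant.

Let $\mathcal P$ be the set of primes of $L$ above $p$. Since $K/k$ is totally ramified above $p$, the group $\Gamma$ has at most $[k:\Q]\leq N$ orbits on $\mathcal P$. The map
$$\Z^{\Omega}\to\Z^{\mathcal P},\qquad m\mapsto\big(\mathrm{ord}_v\,\beta^m\big)_{v\in\mathcal P},$$
is $\Gamma$-equivariant. The $\beta_j$ have absolute value one at all places not above $p$, so its kernel is $\Lambda$ by Kronecker's theorem.

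Let $W$ be an irreducible complex representation of $\Gamma$ occurring in $\C^{\Omega}$. It occurs in some $\C^{\Omega_i}$, so $\dim W\leq N$. Its multiplicity in a transitive permutation representation is at most $\dim W$. Therefore $\Hom_\Gamma(W,\Lambda\otimes\C)$ is the kernel of a linear map
$$\bigoplus_{i\in I}\Hom_\Gamma(W,\C^{\Omega_i})\longrightarrow\Hom_\Gamma(W,\C^{\mathcal P})$$
whose target has dimension at most $N^2$. In a basis adapted to the direct sum, such a kernel is spanned by vectors with at most $N^2+1$ non-zero coordinates. Each of these maps $W$ into some $\Lambda_J\otimes\C$ with $|J|\leq N^2+1$. So these subspaces span every isotypic component of $\Lambda\otimes\C$.
\end{proof}

\subsection{Simultaneous independence}

\begin{theorem}\label{unbounded}
Assume that $p>p_1(N^3+N)$. Then, whatever the cardinality of $I$, every $a\in\F_p^*$ is generic for $\cF$.
\end{theorem}
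\begin{proof}
Let $|J|\leq N^2+1$. Then $\cF_J=\bigoplus_{i\in J}\cF_i$ is a cyclotomic family of size $N^3+N$. Let $H_J$ and $s_J$ be the projections of $H$ and $s$. They are the objects attached to $\cF_J$, and the projection of $S$ lies in $Z_{H_J}(s_J)^{\circ}$. By Theorem \ref{bounded} and Lemma \ref{gen}, this group lies in the Zariski closure of $\langle s_J\rangle$. Hence $\eps^m=1$ on $S$ for all $m\in\Lambda_J$. Since the character group of $S$ is torsion free, Proposition \ref{short} gives the same for all $m\in\Lambda$.
\end{proof}

\section{Application to exponential sums}

\subsection{Exponential sums on arbitrary varieties}

A {\em datum of size $D$} over $\F_p$ consists of a closed subscheme $X\subset\A^D$ defined by at most $D$ equations of degree at most $D$, polynomials $f,g_1,\dots,g_D$ of degree at most $D$ with the $g_j$ invertible on $X$, and characters $\chi_1,\dots,\chi_D$ of $\F_p^*$. For $t\in\F_{p^r}$ put
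$$\Sigma_r(t)=\sum_{x\in X(\F_{p^r})}\psi\big(\mathrm{Tr}(tf(x))\big)\prod_j\chi_j\big(\mathrm{N}g_j(x)\big),$$
where the trace and the norm are taken down to $\F_p$. For $a\in\F_p^*$ let $L(a,T)=\exp\sum_r\Sigma_r(a)T^r/r$. We take for $k$ the field of values of the $\chi_j$.

\begin{proposition}\label{source}
There is $N=N(D)$ with the following property. For $p>N+1$, every datum of size $D$ gives rise to a cyclotomic family $\cF=\bigoplus\cF_i$ of size $N$ over $k$, with the $\cF_i$ irreducible and pairwise non-isomorphic, and to non-zero integers $e_i$, such that
$$L(a,T)=\prod_i\det(1-T\,\mathrm{Fr}_a\mid\cF_i)^{e_i}\qquad(a\in\F_p^*).$$
\end{proposition}
\begin{proof}
Let $\mathcal R^j$ be the $j$-th direct image with compact supports of $\cL_{\psi(tf)}\otimes\bigotimes_l\cL_{\chi_l(g_l)}$ under $X\times\Gm\to\Gm$. It vanishes for $j>2D$. By [SFFK, Sections 6 and 7], the generic rank, the number of singular points and the Swan conductors of $\mathcal R^j$ are bounded in terms of $D$ alone. So all the $\mathcal R^j$ are lisse on an open set $U\subset\Gm$ which omits at most $N$ geometric points. We define the $\cF_i$ and $e_i$ by writing
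$$\sum_j(-1)^{j+1}[\mathcal R^j]=\sum_ie_i[\cF_i]$$
in the Grothendieck group of lisse sheaves on $U$. Then {\bf a.} holds for suitable $N$, and {\bf b.} holds on $U$ by [De, 3.3.1--3.3.4 and 3.4.1]. The trace formula gives
\begin{equation}\label{trace}
\sum_ie_i\tr(\mathrm{Fr}_t\mid\cF_i)=-\Sigma_r(t)\qquad(t\in U(\F_{p^r})).
\end{equation}

Let $\sigma$ be any automorphism of $\overline{\Q}$ extending $\sigma_c$. After a constant twist, $\cF_i$ has determinant of finite order. By L. Lafforgue's theorem [Laf, VII.6], there is then an irreducible lisse sheaf ${}^\sigma\!\cF_i$ on $U$ whose Frobenius polynomials are the $\sigma$-conjugates of those of $\cF_i$. These sheaves are pairwise non-isomorphic. We have $\sigma(\Sigma_r(t))=\Sigma_r(ct)$. So (\ref{trace}), Chebotarev's theorem and the linear independence of characters give a permutation $i\mapsto i'$ with $e_{i'}=e_i$ and
$${}^\sigma\!\cF_i\simeq[t\mapsto ct]^*\cF_{i'}\quad\mbox{on }U\cap c^{-1}U.$$

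It follows that $\cF_{i'}$ extends to a lisse sheaf on $cU$, and that its eigenvalues at $ct$ are the $\sigma$-conjugates of those of $\cF_i$ at $t$, for all $t\in U$. As $p-1>N$, the sets $cU$ cover $\Gm$ and $U$ has a rational point. So $\cF$ is lisse on $\Gm$ and satisfies {\bf b.} and {\bf c.} The formula for $L(a,T)$ holds for $a\in U(\F_p)$ by (\ref{trace}), and for all $a$ by conjugation.
\end{proof}

To a finite collection of data we attach the direct sum of the corresponding families. Let $H$ and $\delta$ be as in Section 2, and let $s=s_1$. Let $\alpha_j$ be the eigenvalues of Frobenius at $a=1$. They include all the reciprocal zeros and poles of all the functions $L(1,T)$ of the collection, and $\lambda_j=\alpha_j/|\alpha_j|$.

\begin{theorem}\label{main}
For each $D$ there is $p_0(D)$ such that the following holds for every prime $p>p_0(D)$. Consider a finite collection of data of size $D$ over $\F_p$. Assume either that all the multiplicative characters have order at most $D$, or that the collection has at most $D$ members. Then:\\
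1. $S=Z_H(s)^{\circ}$ is a torus, and it is contained in the Zariski closure of $\langle s\rangle$.\\
2. If $\prod\lambda_j^{m_j}$ is a root of unity, then $\prod\eps_j^{m_j}=1$ on $S$. The converse holds if $\delta=0$.\\
3. The group generated by the $\lambda_j$ has rank $\dim S+\delta$. If $s$ acts on $H$ by an inner automorphism, this rank is $\mathrm{rank}\,H+\delta$.\\
4. If the family of one of the data has rank $n\geq2$ and connected geometric monodromy group $SL_n$, then its polynomial $P_1$ is irreducible over $\Q^{\ab}$.
\end{theorem}
\begin{proof}
By Proposition \ref{source}, we may apply Theorem \ref{unbounded} in the first case, with $k=\Q(e^{2\pi i/D!})$, and Theorem \ref{bounded} in the second. So the point $1$ is generic. Lemma \ref{gen} gives 1. and the first assertions of 2. and 3. If $\delta=0$ then $S=\Theta_1^{\circ}$, so a character of $\Theta_1$ which is trivial on $S$ has finite order. A semisimple inner automorphism fixes a maximal torus pointwise, which completes 3. Finally 4. is Proposition \ref{irr}.
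\end{proof}

\begin{remark} {\rm
1. For $p>d$, the primitive even Dirichlet characters of $\F_p[T]$ modulo $T^{d+1}$ correspond to the sums $\sum_x\psi(f(x))$ with $\deg f=d$ and $f(0)=0$. So the theorem applies to the zeros of all their $L$-functions together.\\
2. Additive sums over $\F_{p^r}$, with $r$ bounded, are covered by regarding $X$ as a scheme over $\F_p$. This replaces $L(T)$ by $L(T^r)$. Here $s$ permutes $r$ geometric summands and need not act on $H$ by an inner automorphism. This is one reason for stating the theorem in terms of the centralizer.}
\end{remark}

\subsection{Isogenies of Artin--Schreier Jacobians}

Let $f\in\F_p[x]$ have degree $d$, with $3\leq d\leq D<p$. Let $C_f$ be the smooth projective model of $y^p-y=f(x)$, and $J_f$ its Jacobian. We call $f$ {\em doubly transitive} if $(f(x)-f(y))/(x-y)$ is irreducible over $\overline{\F}_p$. This means that the tame sheaf $\cG_f=f_*\overline{\Q}_\ell/\overline{\Q}_\ell$ is geometrically irreducible.

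Let $\cF_f$ be the restriction to $\Gm$ of the Fourier transform of $\cG_f$. We use the following facts ([Lau], [Ka, Chapter 7]). The sheaf $\cF_f$ is lisse of rank $d-1$ and pure of weight $1$, with stalks $H^1_c(\A^1_{\overline{\F}_p},\cL_{\psi(af)})$. For $f$ doubly transitive it is geometrically irreducible, and it determines $\cG_f$ geometrically. Its breaks at $\infty$ are at most $1$. It is tame at $0$, where a generator $\gamma$ of tame inertia has as eigenvalues the $d$-th roots of unity other than $1$. In particular
\begin{equation}\label{minus}
\tr(\gamma\mid\cF_f)=-1.
\end{equation}
Thus $\cF_f$ is a cyclotomic family of size $D$ over $\Q$. The eigenvalues of Frobenius on $H^1(C_f)$ are those of the sheaves $\cF_{cf}$, $c\in\F_p^*$, at the point $1$.

\begin{lemma}\label{lie}
Let $f,g$ be doubly transitive of degrees between $3$ and $D$, with $p$ large in terms of $D$. Let $H$ be attached to a direct sum of families which includes $\cF_f$ and $\cF_g$.\\
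1. $\cF_f$ is an irreducible $H$-module.\\
2. If $\cF_f$ and $\cF_g$ are isomorphic $H$-modules, then $\cG_g\simeq\cG_{f+b}$ geometrically, for some $b\in\overline{\F}_p$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the geometric fundamental group of $\Gm$. Every finite quotient of $\Pi$ of order prime to $p$ is generated by $\gamma$.\\
1. Let $V$ be the representation of $\Pi$ given by $\cF_f$. Suppose that $V$ is a direct sum of $e\geq2$ subspaces permuted by $\Pi$, necessarily transitively. As $e<p$, the permutation group has order prime to $p$. So $\gamma$ acts as an $e$-cycle and has trace $0$, contrary to (\ref{minus}). Hence $V$ is primitive.

In particular $V$ is $H$-isotypic, and $\End_H(V)=\End(M)$, where $M$ is the multiplicity space. The group $\Pi$ acts on this algebra through a finite subgroup $B\subset PGL(M)$. By Jordan's theorem, for $p$ large the inverse image of $B$ in $SL(M)$ has a normal abelian Sylow $p$-subgroup. Its eigenspaces give a decomposition of $V$ permuted by $\Pi$. So this subgroup consists of scalars, and it is trivial since $\dim M<p$. Thus $B$ has order prime to $p$ and is cyclic. If $\dim M>1$ it fixes a non-scalar element of $\End(M)$, which contradicts Schur's lemma. Hence $\dim M=1$.\\
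2. The line $\Hom_H(\cF_f,\cF_g)$ defines a rank one sheaf $\cL$, geometrically of finite order, with $\cF_g\simeq\cF_f\otimes\cL$. It is tame at $0$ and has break at most $1$ at $\infty$. So geometrically it is the product of a Kummer sheaf and of $\cL_{\psi(bt)}$, for some $b\in\overline{\F}_p$. By (\ref{minus}), applied to $f$ and to $g$, the Kummer sheaf is trivial. Hence $\cF_g\simeq\cF_{f+b}$ geometrically, and Fourier inversion gives the result.
\end{proof}

\begin{theorem}\label{isog}
Let $f,g\in\F_p[x]$ be doubly transitive of degrees between $3$ and $D$, with $p$ large in terms of $D$. The following are equivalent:\\
(i) $J_f$ and $J_g$ are isogenous over $\overline{\F}_p$;\\
(ii) $f(x)-cg(y)-b$ is reducible over $\overline{\F}_p$, for some $c\in\F_p^*$ and $b\in\overline{\F}_p$.\\
If $\deg f\notin\{7,11,13,15,21,31\}$, they are also equivalent to\\
(iii) $C_f$ and $C_g$ are isomorphic over $\overline{\F}_p$.
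\end{theorem}
\begin{proof}
The number of irreducible factors in (ii) is $1+\dim\Hom(\cG_f,\cG_{cg+b})$, computed geometrically. So (ii) says that $\cG_f\simeq\cG_{cg+b}$ geometrically for some $c$ and $b$. Note also that $C_{cg+b}\simeq C_g$ over $\overline{\F}_p$.

Assume (ii). The two sheaves have finite monodromy, so they become isomorphic over a finite field. Over that field $C_f$ and $C_{cg+b}$ have the same zeta function, and Tate's isogeny theorem gives (i).

Assume (i). Apply Theorem \ref{unbounded} to the sum of the $2(p-1)$ families $\cF_{cf}$ and $\cF_{cg}$, at the point $1$. Up to roots of unity, $\bigoplus_c\cF_{cf}$ and $\bigoplus_c\cF_{cg}$ have the same eigenvalues. Hence they have the same set of weights for the torus $S=Z_H(s)^{\circ}$.

By [St, Theorem 7.5], the semisimple automorphism $s$ preserves a Borel subgroup of $H$ and a maximal torus $T$ in it. Let $T'\subset S$ be the identity component of the group of fixed points of $s$ in $T$. Since $s$ acts with finite order on the characters of $T$, an $s$-invariant character is determined by its restriction to $T'$. The sum $\nu$ of the positive coroots is a cocharacter of $T'$. By Lemma \ref{lie}, each of our families is an irreducible $H$-module. Its highest weight is $s$-invariant, and is the only one of its weights at which $\nu$ is maximal.

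Among the $T$-weights of $\bigoplus_c\cF_{cf}$, choose $\mu$ with $\langle\mu,\nu\rangle$ maximal. It is the highest weight of some $\cF_{c_1f}$. Some $\cF_{c_2g}$ has a weight $\mu'$ with the same restriction to $T'$. The maximum of $\nu$ is the same on both sides, so $\mu'$ is the highest weight of $\cF_{c_2g}$. Hence $\mu=\mu'$, and these two $H$-modules are isomorphic. Lemma \ref{lie} now gives (ii).

Clearly (iii) implies (i). Finally assume (ii). The covers $f$ and $cg+b$ then correspond to two doubly transitive actions of one group, of order prime to $p$, with the same character. If the actions are isomorphic, then $f(x)=cg(ux+v)+b$ for some $u,v\in\overline{\F}_p$, and (iii) holds. Suppose that they are not. By [SGA1, XIII, 2.12] the group is generated by inertia generators, one for each branch point, with product $1$. Riemann's existence theorem gives two complex covers with these two actions and the same ramification. They have genus $0$ and a common totally ramified branch point. So they are indecomposable polynomials $f_1,g_1$, not related by a linear substitution, with $f_1(x)-g_1(y)$ reducible. By the theorem of Fried and Feit (see [CaCo]; it uses the classification of finite simple groups), such pairs exist only in degrees $7$, $11$, $13$, $15$, $21$ and $31$.
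\end{proof}

\subsection{An example}

Let $\chi$ be the quadratic character. For $z\in\F_p^*$ consider the sum
$$\sum_{x\in\F_p^*}\chi(x)\psi(x^7+zx).$$
Its family $\cF_z$ is the Fourier transform of the direct image of $\cL_{\chi(x)}$ by $x^7+zx$. It has rank $7$ and weight $1$, and it is tame at $0$. The substitution $a=u^7$, $x=y/u$ turns $a(x^7+zx)$ into $y^7+zu^6y$. By [Ka, Theorem 9.1.1], the Fourier transform of $\cL_{\chi(y)}\otimes\cL_{\psi(y^7)}$ has geometric monodromy group $G_2$ for $p$ large. So the connected geometric monodromy group of $\cF_z$ is $G_2$. The normalizer of $G_2$ in $GL_7$ is its product with the scalars. Hence the seven reciprocal zeros of the $L$-function have the form
$$\alpha_z,\qquad\alpha_zv_z^{\pm1},\qquad\alpha_zw_z^{\pm1},\qquad\alpha_z(v_zw_z)^{\pm1}.$$

Let $Z\subset\F_p^*$ be any set of elements with distinct seventh powers. We check that $H=G_2^{\,Z}$ for the sum of the $\cF_z$, $z\in Z$. If not, two of the projections of $\mathrm{Lie}\,H$ factor through the same simple ideal. Since $G_2$ has only one irreducible representation of dimension $7$, two families $\cF_z$ and $\cF_{z'}$ are then isomorphic $H$-modules. As in Lemma \ref{lie}, they differ geometrically by a Kummer sheaf and a sheaf $\cL_{\psi(bt)}$. By stationary phase [Lau], wild inertia at $\infty$ acts on $\cF_z$ through the characters $\cL_{\psi(\xi t)}$, where $\xi$ runs through $0$ and the critical values of $x^7+zx$. These are the roots of
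$$\xi\,\big(7^7\xi^6+6^6z^7\big)=0.$$
Their sum is zero, so $b=0$. Then $z^7=z'^7$, a contradiction.

The element $s$ acts on $H$ by an inner automorphism, so $S$ is a maximal torus. By Theorem \ref{main}, for all large $p$ the $2|Z|$ numbers $v_z,w_z$ are multiplicatively independent. If $p\not\equiv1\pmod7$ we may take $Z=\F_p^*$, which gives $2(p-1)$ independent numbers.

\section{Linear independence: remarks on the general case}

We end with four questions which the method does not answer.\\

{\bf The constant part.} The integer $\delta$ accounts for the Weil numbers which do not move with $a$. For $f=0$ the group $H$ is trivial, and $L(a,T)$ may be the zeta function of an arbitrary affine variety. Theorem \ref{main} says nothing about relations among such numbers. It shows that they are the only source of relations not visible on the monodromy group.\\

{\bf Characters of large order.} Proposition \ref{short} uses the fact that $K$ has boundedly many primes above $p$. This fails when $k$ contains all the $(p-1)$-th roots of unity. We do not know whether the conclusions of Theorem \ref{main} hold when the number of sums and the orders of the characters are both unbounded.\\

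{\bf Galois groups.} When $H=SL_n$, Proposition \ref{irr} shows that the Galois group of $P_a$ over $\Q^{\ab}$ is transitive. One may expect it to be the full symmetric group, but we have no proof.\\

{\bf Fixed characteristic.} An additive sum over $\F_{p^r}$ has at most $p-1$ conjugates, whereas the size of its family grows with $r$. So the argument does not apply when $p$ is fixed and $r$ tends to infinity. This is the range in which the sieve of [Ko] and [PG] operates.

\begin{thebibliography}{99999}
\bibitem[AD]{AD} Amoroso (F), Dvornicich (R).-- {\em A lower bound for the height in abelian extensions}, J. Number Theory, {\bf 80}, 2000, p. 260-272.
\bibitem[AhSh]{AhSh} Ahmadi (O), Shparlinski (I).-- {\em On the distribution of the number of points on algebraic curves in extensions of finite fields}, Math. Res. Lett., {\bf 17}, 2010, p. 689-699.
\bibitem[AZ]{AZ} Amoroso (F), Zannier (U).-- {\em A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci., {\bf 29}, 2000, p. 711-727.
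\bibitem[CaCo]{CaCo} Cassou-Nogu\`es (P), Couveignes (J.-M).-- {\em Factorisations explicites de $g(y)-h(z)$}, Acta Arith., {\bf 87}, 1999, p. 291-317.
\bibitem[CFJ]{CFJ} Cha (B), Fiorilli (D), Jouve (F).-- {\em Independence of the zeros of elliptic curve $L$-functions over function fields}, Int. Math. Res. Not., 2017, p. 2614-2661.
\bibitem[Cha]{Cha} Cha (B).-- {\em Chebyshev's bias in function fields}, Compos. Math., {\bf 144}, 2008, p. 1351-1374.
\bibitem[Chav]{Chav} Chavdarov (N).-- {\em The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J., {\bf 87}, 1997, p. 151-180.
\bibitem[Chi]{Chi} Chin (C).-- {\em Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc., {\bf 17}, 2004, p. 723-747.
\bibitem[De]{De} Deligne (P).-- {\em La conjecture de Weil II}, Publ. Math. IH\'ES, {\bf 52}, 1980, p. 137-252.
\bibitem[Fi]{Fi} Fisher (B).-- {\em Distinctness of Kloosterman sums}, Contemp. Math., {\bf 133}, 1992, p. 81-102.
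\bibitem[Ka]{Ka} Katz (N.M).-- {\em Exponential sums and differential equations}, Annals of Math. Studies, {\bf 124}, Princeton, 1990.
\bibitem[Ko]{Ko} Kowalski (E).-- {\em The large sieve, monodromy, and zeta functions of algebraic curves II: independence of the zeros}, Int. Math. Res. Not., 2008.
\bibitem[Laf]{Laf} Lafforgue (L).-- {\em Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math., {\bf 147}, 2002, p. 1-241.
\bibitem[Lau]{Lau} Laumon (G).-- {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES, {\bf 65}, 1987, p. 131-210.
\bibitem[LP]{LP} Loxton (J.H), van der Poorten (A.J).-- {\em Multiplicative dependence in number fields}, Acta Arith., {\bf 42}, 1983, p. 291-302.
\bibitem[PG]{PG} Perret-Gentil (C).-- {\em Roots of $L$-functions of characters over function fields, generic linear independence and biases}, Algebra Number Theory, {\bf 14}, 2020, p. 1291-1329.
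\bibitem[Ro]{Ro} Rohrlich (D).-- {\em On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math., {\bf 75}, 1984, p. 409-423.
\bibitem[RS]{RS} Rubinstein (M), Sarnak (P).-- {\em Chebyshev's bias}, Experiment. Math., {\bf 3}, 1994, p. 173-197.
\bibitem[Se]{Se} Serre (J.-P).-- {\em Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, in {\em \OE uvres}, vol. IV, Springer, 2000.
\bibitem[SFFK]{SFFK} Sawin (W), Forey (A), Fres\'an (J), Kowalski (E).-- {\em Quantitative sheaf theory}, J. Amer. Math. Soc., {\bf 36}, 2023, p. 653-726.
\bibitem[SGA1]{SGA1} Grothendieck (A).-- {\em Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math., {\bf 224}, Springer, 1971.
\bibitem[St]{St} Steinberg (R).-- {\em Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc., {\bf 80}, 1968.
\end{thebibliography}

\end{document}
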